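# Finitely generated maximal subgroups of hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract** We show that every arithmetic lattice of simplest type in $\mathrm{Isom}(\mathbb H^n)$, $n\ge 4$, has a finitely generated maximal subgroup of infinite index, something which cannot happen for $n\le 3$. It is obtained from a finitely generated subgroup which has finitely many double cosets and lies in no proper subgroup of finite index.

**AMS Classification** 20E28; 20E26, 22E40, 57M10

**Keywords** Maximal subgroups, double coset decompositions, hyperbolic lattices, engulfing, virtual fibring

## 1 Introduction

**Definition** Let $H$ be a subgroup of a group $\Gamma$. We call $H$ **maximal** if $H\ne\Gamma$ and no subgroup lies strictly between the two, and **engulfed** if some proper subgroup of finite index contains it. It has **finite bi-index** if $\Gamma=HFH$ for a finite set $F$.

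Margulis and Soifer [MS] proved that a finitely generated linear group has maximal subgroups of infinite index unless it is virtually solvable. These subgroups come from Zorn's lemma, and little is known about their structure; see the survey [GGS]. Their work led to the following problem, which we consider for lattices in $\mathrm{Isom}(\mathbb H^n)$.

**The finite generation question** *Can a maximal subgroup of infinite index in a lattice be finitely generated?*

For $n=2$ the answer is no, by Scott's separability theorem [Sc]. For $n=3$ it is again no, by a theorem of Glasner, Souto and Storm [GSS]. For $n\ge4$, Sun [S1, S2] found non-separable finitely generated subgroups in many lattices, including all arithmetic lattices of simplest type. He did so by carrying the spiralling surfaces of Rubinstein and Wang [RW] over to amalgams of hyperbolic 3–manifold groups. This is the closest earlier work, but non-separability gives no control over the generators of a maximal subgroup. To our knowledge the question was open for every $n\geq 4$.

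The control we need comes from the paper of Niblo and Wise [NW] on Long's engulfing property [L]. They observed that the surface subgroup of [RW] has finite bi-index (the term is Cornulier's [C]), so that only finitely many subgroups contain it. In a second example they proved that a subgroup is not engulfed by comparing the degrees with which the two ends of a cylinder lift to a finite cover. We shall make both arguments work for a single subgroup of a hyperbolic lattice.

Call a lattice $\Gamma<\mathrm{Isom}(\mathbb H^n)$ **admissible** if it satisfies two conditions:

- some hyperplane $\Pi$ has a stabiliser in $\Gamma$ which acts on it with finite covolume;
- $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index which is RFRS in the sense of [A1], and each geometrically finite subgroup of $\Gamma_0$ is a retract of a finite index subgroup of $\Gamma_0$.

Arithmetic lattices of simplest type are admissible, by Bergeron, Haglund and Wise [BHW] together with [A1]. They include $\mathrm O^+(n,1;\mathbb Z)$ and, for even $n$, all arithmetic lattices. By [A1, A2, HW], a cocompact lattice satisfying the first condition is also admissible if it acts geometrically on a CAT(0) cube complex.

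We prove that **every admissible lattice with $n\geq4$ has a finitely generated maximal subgroup of infinite index**. This holds for the given lattice, which may have torsion or cusps, without passing to a subgroup of finite index. Section 2 uses Kielak's fibring theorem to find two infinite cyclic covers which agree along certain totally geodesic hypersurfaces. In Section 3 we cut and reglue them to obtain a finitely generated proper subgroup which is not engulfed (Theorem 1). In Section 4 we show that this subgroup has finite bi-index (Theorem 2), and the result follows.

## 2 The fibrations of Kielak

Let $\Lambda$ be a finitely generated group, with word length $|\cdot|$. A *virtual character* is a homomorphism from a finite index subgroup of $\Lambda$ to $\mathbb Q$, two being identified if they agree on a finite index subgroup. Virtual characters form a rational vector space $V(\Lambda)$, with norm
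$$\|\phi\|=\sup_{g\neq1}|\phi(g)|/|g|.$$
Taking powers shows that the supremum does not depend on the domain chosen for $\phi$. A homomorphism of finitely generated groups induces a bounded linear map between these spaces, and the inclusion of a finite index subgroup induces a linear homeomorphism. We call $\phi$ *fibred* if it is non-zero and has finitely generated kernel. This too is independent of the domain.

We use Kielak's theorem in the following form, which is [K, Theorem 5.2] combined with Sikorav's criterion as in the proof of [K, Theorem 5.3].

> If $\Lambda$ is an infinite finitely generated RFRS group with $b_1^{(2)}(\Lambda)=0$, then there are a finite index subgroup $\Lambda'$ and an open set $U\subset H^1(\Lambda';\mathbb R)$ such that the closure of $U$ contains $H^1(\Lambda;\mathbb R)$ and every non-zero rational class in $U$ is fibred.

Lattices in $\mathrm{Isom}(\mathbb H^m)$ have $b_1^{(2)}=0$ when $m\ge3$ [D, G]. The first part of the next lemma is a version of the openness theorem of [BNS] which is uniform over finite index subgroups.

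**Lemma 1** *The fibred virtual characters form an open subset of $V(\Lambda)$. If $\Lambda$ is a RFRS lattice in $\mathrm{Isom}(\mathbb H^m)$, $m\geq3$, this subset is dense.*

**Proof** Density follows by applying Kielak's theorem to the domain of a given virtual character.

For openness let $\phi$ be fibred. We may assume that it maps $\Lambda$ onto $\mathbb Z$. Choose $t$ with $\phi(t)=1$ and a finite symmetric generating set $S$ of $\ker\phi$, and use the word metric $d$ given by $S\cup\{t^{\pm1}\}$. Choose $\ell\geq1$ so that each $t^{\pm1}st^{\mp1}$, $s\in S$, is a word of length at most $\ell$ in $S$. Put $\delta=1/(2\ell+2)$.

Let $\eta\colon\Lambda'\to\mathbb Q$ be a virtual character with $\|\eta\|\le\delta$. The function
$$f(x)=\inf_{g\in\Lambda'}\big(\eta(g)+\delta\,d(g,x)\big)$$
on $\Lambda$ is finite and $\delta$–Lipschitz, and $f(gx)=\eta(g)+f(x)$ for $g\in\Lambda'$. Put $h=\phi+f$. Then $h$ increases by between $1-\delta$ and $1+\delta$ along each $t$–edge of the Cayley graph, so $\phi+\eta\ne0$. Along each $S$–edge it changes by at most $\delta$.

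Let $\Delta$ be the subgraph spanned by the vertices with $|h|\le3$. Each coset $x\langle t\rangle$ meets $\Delta$ in a non-empty segment. We claim that for $s\in S$ the segments of $x\langle t\rangle$ and $xs\langle t\rangle$ lie in the same component of $\Delta$. This is clear if $|h(x)|\le2$. If $h(x)>2$, join $xt^{-1}$ to $xst^{-1}$ by at most $\ell$ edges labelled in $S$. At every vertex of this path $h$ is within $\frac12$ of $h(x)-1$, so the claim follows by induction on $\lfloor2|h(x)|\rfloor$. If $h(x)<-2$, use $xt$ and $xst$ instead.

Thus $\Delta$ is connected. The group $\ker(\phi+\eta)$ acts freely on it. There are finitely many orbits of vertices, since $\Lambda'$ has finite index and $(\phi+\eta)(\Lambda')$ is cyclic. So this kernel is finitely generated. ∎

**Lemma 2** *Let $\Lambda$ be a lattice in $\mathrm{Isom}(\mathbb H^m)$, $m\geq2$, and let $\phi\colon\Lambda\to\mathbb Z$ be fibred. If the orbit of a hyperplane $\Theta$ is locally finite, then $\phi$ is non-zero on the stabiliser of $\Theta$.*

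**Proof** Map a finite-valence Cayley graph of $N=\ker\phi$ equivariantly into $\mathbb H^m$. Since $N$ is an infinite normal subgroup, its limit set is the whole sphere, so the image meets every hyperplane. The image is compact modulo $N$, so by local finiteness the translates of $\Theta$ fall into finitely many $N$–orbits. These orbits correspond to the elements of $\phi(\Lambda)/\phi(\mathrm{Stab}\,\Theta)$. ∎

From now on $\Gamma$ is admissible and $n\ge4$. We call the $\Gamma$–translates of $\Pi$ *walls*. They form a locally finite family.

Choose non-trivial generators $s_1,\dots,s_k$ of $\Gamma$. Put $s_0=1$, $s_{-j}=s_j^{-1}$ and $I=\{-k,\dots,k\}$. Choose points $\xi_0,\dots,\xi_k$ at infinity such that $\xi_0,\dots,\xi_k,s_1\xi_1,\dots,s_k\xi_k$ are distinct. Every neighbourhood of a point at infinity contains a wall. So there are walls $\Pi_j$, $j\in I$, with pairwise disjoint closures in $\overline{\mathbb H}{}^n$ and with
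$$s_j\Pi_j=\Pi_{-j}\qquad(j\in I).$$
Give each $\Pi_j$ a positive and a negative side in such a way that $s_j$ respects the signs.

**Lemma 3** *There is a finite index subgroup $\Gamma_1\le\Gamma_0$ with the following properties, where $C_j$ denotes the stabiliser of $\Pi_j$ in $\Gamma_1$.*

(i) *If $g\in\Gamma_1$ and $g\Pi_i$ meets $\Pi_j$, then $i=j$ and $g\in C_j$.*

(ii) *$C_j$ preserves the sides of $\Pi_j$, and $s_jC_js_j^{-1}=C_{-j}$.*

(iii) *There are retractions $r_j\colon\Gamma_1\to C_j$ with $r_j(C_i)=1$ for $i\ne j$.*

**Proof** Choose open neighbourhoods $B_j$ of the $\overline\Pi_j$ in $\overline{\mathbb H}{}^n$ with disjoint closures. The complement of $B_j$ has bounded orthogonal projection to $\Pi_j$. By residual finiteness we can therefore choose a finite index subgroup $C_j$ of $\mathrm{Stab}_{\Gamma_0}(\Pi_j)$ whose Dirichlet polyhedron, centred at a fixed point of $\Pi_j$, contains $\mathbb H^n-B_j$ in its interior. Passing to smaller subgroups gives (ii).

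These polyhedra are finite sided, since $C_j$ is a lattice on $\Pi_j$. By Klein's combination theorem the $C_j$ generate their free product $L$, and the intersection of the polyhedra is a fundamental polyhedron for $L$. So $L$ is geometrically finite. A non-trivial element of $C_j$ maps $\mathbb H^n-B_j$ into $B_j-\Pi_j$. Applying reduced words shows that (i) holds for $g\in L$.

Next, the set of $g\in\Gamma$ for which $g\Pi_i$ meets $\Pi_j$ is a finite union of double cosets $C_jgC_i$. To see this, remove a $\Gamma$–invariant family of disjoint open horoballs at the cusps, if there are any. What remains of $\Pi_j$ is compact modulo $C_j$. A wall which meets $\Pi_j$ shares a complete geodesic with it, and so meets this remainder. Local finiteness now gives the assertion.

The group $L$ is a retract of a finite index subgroup of the residually finite group $\Gamma_0$, and hence is separable. Choose a finite index subgroup $\Gamma_1\geq L$ which retracts to $L$ and omits those of our finitely many double coset representatives which are not in $L$. It then misses their double cosets. This gives (i), and shows that $C_j$ is the whole stabiliser of $\Pi_j$ in $\Gamma_1$. For (iii), compose the retraction with the projections $L\to C_j$. ∎

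Write $\Lambda[d]$ for the intersection of the subgroups of index at most $d$ in $\Lambda$. Any homomorphism $\Lambda\to\Lambda'$ sends $\Lambda[d]$ into $\Lambda'[d]$. Put $G=\Gamma_1[d]$ and $D_j=C_j[d]$. By Lemma 3,
$$G\cap C_j=r_j(G)=D_j,\qquad s_jD_js_j^{-1}=D_{-j}.$$
The hypersurfaces $W_j=D_j\backslash\Pi_j$ are disjoint, embedded and two-sided in $G\backslash\mathbb H^n$.

**Lemma 4** *For all large $d$ the union of the $W_j$ has connected complement.*

**Proof** Let $T$ be the tree dual to the $\Gamma_1$–translates of the $\Pi_j$. The group $\Gamma_1/G$ acts on the finite graph $G\backslash T$. The edges $e_j$ corresponding to the $W_j$ lie in distinct orbits. We must show that deleting all of them leaves the graph connected.

Each of the two regions adjacent to $\Pi_j$ has another bounding hyperplane, because every half-space contains $\Gamma_1$–translates of $\Pi_j$. The stabiliser of that hyperplane provides an element $a\in\Gamma_1-C_j$ preserving the region. The retract $C_j$ is separable, so $a\notin GC_j$ for large $d$.

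It follows that the subgraph formed by the orbit of $e_j$ has no vertex of valence one. It therefore contains a circuit, and after translating we may assume that the circuit contains $e_j$. The rest of this circuit joins the ends of $e_j$ and uses none of the deleted edges. ∎

**Lemma 5** *For a suitable $d$ satisfying Lemma 4 there are fibred homomorphisms $\alpha,\beta\colon G\to\mathbb Z$, fibred surjections $\psi_j\colon D_j\to\mathbb Z$, and pairwise distinct primes $p_j,q_j\geq5$, $j\in I$, such that*
$$\alpha(c)=p_j\psi_j(c),\qquad\beta(s_jcs_j^{-1})=q_j\psi_j(c)\qquad(c\in D_j).$$

**Proof** The restriction map $\pi\colon V(\Gamma_1)\to\prod_jV(C_j)$ is continuous. It has the bounded linear right inverse $(a_j)\mapsto\sum a_j\circ r_j$, so it is open and surjective.

Let $\mathcal U$ be the set of fibred virtual characters of $\Gamma_1$ whose restriction to every $C_j$ is fibred. Since $C_j$ is a RFRS lattice in dimension $n-1\ge3$, Lemma 1 applies to $C_j$ as well as to $\Gamma_1$. Hence $\mathcal U$ is open and dense, and so is $\pi(\mathcal U)$.

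The isomorphisms $C_j\to C_{-j}$ given by conjugation by $s_j$ induce a homeomorphism of $\prod V(C_j)$. The open dense set $\pi(\mathcal U)$ meets its image under this homeomorphism. So there are $\alpha_0,\beta_0\in\mathcal U$ with $\beta_0(s_jcs_j^{-1})=\alpha_0(c)$ on a finite index subgroup of each $C_j$.

Choose $d$ so large that Lemma 4 holds and both characters are defined on $G$. The equalities then hold on $D_j$. After scaling we may assume that both characters are integral on $G$. Write $\alpha_0|_{D_j}=x_j\psi_j$, where $x_j$ is a positive integer and $\psi_j$ maps onto $\mathbb Z$.

By the prime number theorem, for large integers $M$ there are distinct primes $p_j,q_j$ with $p_j/M$ and $q_j/M$ as close as we like to $x_j$. For $g\in G$ put
$$\alpha(g)=M\alpha_0(g)+\sum_j(p_j-Mx_j)\,\psi_j(r_j(g)),$$
$$\beta(g)=M\beta_0(g)+\sum_j(q_j-Mx_j)\,\psi_j\big(s_j^{-1}r_{-j}(g)s_j\big).$$
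These are integral and have the required restrictions. They are fibred because $\alpha/M$ and $\beta/M$ lie in the open set $\mathcal U$. ∎

## 3 The example

Fix the data of Lemma 5. The $G$–translates of the $\Pi_j$ cut $\mathbb H^n$ into closed convex regions, which $G$ permutes transitively by Lemma 4. Let $R$ be one of these regions and $P$ its stabiliser in $G$.

Let $U_j^\pm$ be the set of $g\in G$ such that $g^{-1}R$ is the region adjacent to $\Pi_j$ on its $\pm$ side. This set is a coset $Pu_j^\pm$, and is invariant under right multiplication by $D_j$. The group $G$ is generated by $P$ and the elements $u_j^+(u_j^-)^{-1}$.

Since $P$ contains a conjugate of every $D_j$, and the primes are distinct, $\alpha(P)=\beta(P)=\mathbb Z$. Put
$$N_\alpha=P\cap\ker\alpha,\qquad Z_\alpha=N_\alpha\backslash R,$$
and define $N_\beta$ and $Z_\beta$ in the same way. Then $Z_\alpha$ and $Z_\beta$ are connected hyperbolic manifolds of infinite volume with totally geodesic boundary.

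**Lemma 6** *The groups $N_\alpha$ and $N_\beta$ are finitely generated.*

**Proof** The finitely generated group $\ker\alpha$ acts on the tree dual to the regions. It has $\sum p_j$ orbits of edges. Its edge stabilisers are conjugates of the groups $\ker\psi_j$, and so are finitely generated. By Bass–Serre theory its vertex stabilisers are finitely generated, and $N_\alpha$ is one of them. The same argument applies to $\beta$. ∎

To describe the boundaries, consider the right $D_j$–sets
$$E_j^\pm=\big(N_\alpha\backslash U_j^\pm\big)\ \sqcup\ \big(N_\beta\backslash U_{-j}^\pm s_j\big).$$
Each is a union of two copies of $\mathbb Z$. We write $x_\alpha^\pm$ for the coset $N_\alpha g$ with $\alpha(g)=x$, and $x_\beta^\pm$ for the coset $N_\beta gs_j$ with $\beta(g)=x$. An element $c\in D_j$ translates the first copy by $p_j\psi_j(c)$ and the second by $q_j\psi_j(c)$.

The boundary of $Z_\alpha\sqcup Z_\beta$ is the disjoint union of the spaces $E_j^\pm\times_{D_j}\Pi_j$, where the pair $(N_\alpha g,z)$ represents the point $N_\alpha gz$, and similarly for $\beta$. It has finitely many components.

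Define $D_j$–equivariant bijections $f_j\colon E_j^+\to E_j^-$ by
$$(p_jy)^+_\alpha\mapsto(q_jy)^-_\beta,\qquad(q_jy)^+_\beta\mapsto(p_jy)^-_\alpha\qquad(y\in\mathbb Z),$$
$$x_\alpha^+\mapsto(x+1)^-_\alpha\ \text{ if }x\equiv1,\qquad x_\alpha^+\mapsto(x-1)^-_\alpha\ \text{ if }x\equiv2\pmod{p_j},$$
and by $x_\alpha^+\mapsto x_\alpha^-$, $x_\beta^+\mapsto x_\beta^-$ in all other cases. On each $D_j$–orbit $f_j$ is affine, with *slope* $q_j/p_j$, $p_j/q_j$ or $1$. As in [RW], the changes of scale will fail to cancel around a loop.

Form $X$ from $Z_\alpha\sqcup Z_\beta$ by identifying $(e,z)$ with $(f_j(e),z)$ for $e\in E_j^+$ and $z\in\Pi_j$. Each identification joins a positive side of $\Pi_j$ to a negative side. So $X$ is a connected hyperbolic manifold, with an atlas whose transition maps lie in $\Gamma$.

The manifold $X$ is complete. Indeed a geodesic of finite length develops into a bounded set, so it crosses walls only finitely often, and the two pieces are complete. Hence
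$$X=H\backslash\mathbb H^n$$
for a subgroup $H\le\Gamma$.

We normalise so that the map $R\to Z_\alpha\subset X$ is $z\mapsto Hz$. The map $R\to Z_\beta\subset X$ is then $z\mapsto Hwz$ for some $w\in\Gamma$. Thus $H$ contains $N_\alpha$ and $wN_\beta w^{-1}$, and we may define $\kappa\colon E_j^\pm\to H\backslash\Gamma$ by $\kappa(N_\alpha g)=Hg$ and $\kappa(N_\beta g)=Hwg$. The charts on the two sides of a glued hypersurface continue one another, so
$$\kappa(f_j(e))=\kappa(e)\qquad(e\in E_j^+).\tag{1}$$

**Theorem 1** *Let $\Gamma$ be an admissible lattice in $\mathrm{Isom}(\mathbb H^n)$, $n\geq4$. The subgroup $H$ is finitely generated, has infinite index in $\Gamma$, and is not engulfed.*

**Proof** The group $H$ is the fundamental group of a finite graph of groups with vertex groups $N_\alpha$ and $N_\beta$, so it is finitely generated by Lemma 6. It has infinite index because $X$ has infinite volume.

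Let $K\geq H$ have finite index in $\Gamma$, and let $\bar\kappa$ be $\kappa$ followed by the projection to $K\backslash\Gamma$. There are positive integers $m,m'$ with
$$K\cap P=P\cap\alpha^{-1}(m\mathbb Z),\qquad w^{-1}Kw\cap P=P\cap\beta^{-1}(m'\mathbb Z).$$
For a fixed $j$ and a fixed sign, $\bar\kappa(x_\alpha^\pm)=\bar\kappa(y_\alpha^\pm)$ if and only if $x\equiv y\pmod m$. The same holds for $\beta$ and $m'$.

We first compare degrees, following [NW, Lemma 3]. By (1) and the first rule defining $f_j$, we have $m\mid p_jy$ if and only if $m'\mid q_jy$. Therefore
$$\frac{m}{\gcd(m,p_j)}=\frac{m'}{\gcd(m',q_j)}\qquad(j\in I).\tag{2}$$
Equation (2) for any index $i\neq j$ shows that $p_j$ divides $m$ and $m'$ to the same power. Equation (2) for $j$ then shows that $p_j\nmid m$.

We can now choose $x\equiv1$ and $y\equiv3\pmod{p_j}$ with $x\equiv y\pmod m$. Then $\bar\kappa(x_\alpha^+)=\bar\kappa(y_\alpha^+)$. Applying (1) gives $\bar\kappa((x+1)_\alpha^-)=\bar\kappa(y_\alpha^-)$, so $x+1\equiv y\pmod m$. Hence $m=1$. By (2), $m'$ divides every $q_j$, so $m'=1$ too. Thus $K$ contains $P$ and $wPw^{-1}$.

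Since $f_j(3_\alpha^+)=3_\alpha^-$, we have $Ku_j^+=Ku_j^-$ for all $j$, and so $G\le K$. In the same way $f_j(1_\beta^+)=1_\beta^-$ gives $wGw^{-1}\le K$. Finally $f_j(0_\alpha^+)=0_\beta^-$ gives $K=Kws_j$ for every $j$. Taking $j=0$ shows that $w\in K$. So $K$ contains all the generators $s_j$, and $K=\Gamma$. ∎

## 4 The double cosets of the example

The double cosets of $H$ are the orbits of its right action on $H\backslash\Gamma$. We shall attach heights to the cosets and show that every orbit contains a coset of bounded height.

Choose a function $h_\alpha\colon R\to\mathbb R$ with $h_\alpha(pz)=h_\alpha(z)+\alpha(p)$ for $p\in P$, and choose $h_\beta$ similarly. Let $\omega\in H\backslash\Gamma$, and let $z$ be a point lying on no wall. The point $\omega z\in X$ lies in just one of the two pieces.

If it lies in $Z_\alpha$, then $\omega=Hg$ with $gz\in R$, and the coset $N_\alpha g$ is uniquely determined. Define the *height* to be $h(\omega,z)=h_\alpha(gz)$. The *tile* of $\omega$ at $z$ is the region $\sigma=g^{-1}R$, together with the group $P_\sigma=g^{-1}Pg$ and the homomorphism $\phi_\sigma(b)=\alpha(gbg^{-1})$. If the point lies in $Z_\beta$, write $\omega=Hwg$ with $gz\in R$ and use $\beta$ instead.

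We record three properties.

(a) $h(\omega\gamma,z)=h(\omega,\gamma z)$ for $\gamma\in\Gamma$, and $h(\omega,bz)=h(\omega,z)+\phi_\sigma(b)$ for $b\in P_\sigma$.

(b) For any point $z$, the set $\{g\in\Gamma: gz\in R\}$ is a finite union of cosets $Pg$, because $G$ has finite index. So only finitely many tiles contain $z$, as $\omega$ varies. If $z$ lies on no wall, only finitely many $\omega$ satisfy a given bound on $|h(\omega,z)|$.

(c) If $\tau$ is a tile of the trivial coset $H$, then $\ker\phi_\tau\le H$.

In the next two lemmas $z$ and $z'$ are points which lie on no wall and are separated by exactly one wall $\Pi^*$. We write $\sigma,\sigma'$ for the tiles of $\omega$ at these points, and $\tau,\tau'$ for those of the trivial coset.

**Lemma 7** *There is a constant $c$, independent of $\omega$, such that*
$$|h(\omega,z')-\rho\,h(\omega,z)|\le c\qquad\text{and}\qquad\phi_{\sigma'}=\rho\,\phi_\sigma\ \text{ on }P_\sigma\cap P_{\sigma'}.$$
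*Here $\rho=1$ if $\sigma=\sigma'$. Otherwise $\rho$ is the slope of the gluing which is crossed, or its inverse if the crossing is from the negative side to the positive side.*

**Proof** If $\sigma=\sigma'$, the difference of the two heights depends only on the tile, and (b) applies.

Otherwise there is $g\in\Gamma$ with $g\Pi^*=\Pi_j$ for some $j$, such that the charts of $\omega$ on the two sides of $\Pi^*$ are given by $eg$ and $f_j(e)g$ for some $e\in E_j^+$. Moving $e$ by an element of $D_j$, we may take $g$ from a fixed finite set. The two heights then differ by bounded amounts from the integers which label $e$ and $f_j(e)$. Since $f_j$ is affine on each of finitely many orbits, the inequality follows.

We have $P_\sigma\cap P_{\sigma'}=g^{-1}D_jg$. On this group the two characters record the translations of $D_j$ at $e$ and at $f_j(e)$, and their ratio is the slope. ∎

**Lemma 8** *There is $b\in P_\tau\cap P_{\tau'}\cap P_\sigma\cap P_{\sigma'}$ with $\phi_\sigma(b)\ne0$.*

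**Proof** Each of $A=\tau\cap\tau'$ and $A'=\sigma\cap\sigma'$ is either the region of a tile or a wall. So each is a closed set whose frontier is a union of walls. Both contain the point where $[z,z']$ crosses $\Pi^*$.

If a frontier wall of $A$ meets a frontier wall of $A'$, let $\Theta$ be their intersection. If not, take a frontier point of $A\cap A'$. It lies on a frontier wall $\Theta$ of one of the two sets, and by connectedness $\Theta$ is contained in the other. In both cases $\Theta\subset A\cap A'$, and $\Theta$ is either a wall or a hyperplane inside a frontier wall of $\sigma$.

Now $\phi_\sigma$ extends to a fibred character on a conjugate of $G$. Its restriction to the stabiliser in $P_\sigma$ of a frontier wall of $\sigma$ is also fibred, being a non-zero multiple of a conjugate of some $\psi_j$. The walls are locally finite, so Lemma 2 applies, in $\mathbb H^n$ or in that frontier wall. It gives an element $b$ which preserves $\Theta$ and on which the extended character is non-zero.

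By (b), only finitely many translates of $R$ contain $\Theta$, and $b$ permutes them. Some positive power of $b$ preserves them all and lies in every $\Gamma$–conjugate of $G$. This power has the required properties. ∎

**Theorem 2** *The subgroup $H$ has finite bi-index in $\Gamma$.*

**Proof** Take a loop in $X$ which passes from $Z_\alpha$ to $Z_\beta$ through a gluing of slope $q_0/p_0$, and returns through one of slope $p_1/q_1$. The product $\lambda$ of these slopes is not $1$. Reversing the loop if necessary, we may assume that $\lambda<1$.

Lift the loop to a path from $z_0$ to $\gamma z_0$, where $\gamma\in H$, and put it in general position. Choose points $z_0,z_1,\dots,z_l=\gamma z_0$ along it, on no wall, so that consecutive points are separated by exactly one wall. Let $\tau_i$ be the tile of the trivial coset at $z_i$. Let $\lambda_i$ be the ratio given by Lemma 7 for this coset and the pair $z_i,z_{i+1}$, so that $\prod\lambda_i=\lambda$. For an arbitrary coset $\omega$, write $\sigma_i$ and $\rho_i$ for the corresponding tiles and ratios, and put $J_i=P_{\tau_i}\cap P_{\sigma_i}$.

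Call $\omega$ *transverse* if for some $i$ there is $b\in J_i$ with $\phi_{\tau_i}(b)=0$ and $\phi_{\sigma_i}(b)\ne0$. By (c) such an element lies in $H$, and by (a)
$$h(\omega b^t,z_i)=h(\omega,z_i)+t\,\phi_{\sigma_i}(b)\qquad(t\in\mathbb Z).$$
There are finitely many possibilities for $(i,\sigma_i)$, and we fix one $b$ for each that admits one. A suitable $t$ then makes the height at $z_i$ smaller in absolute value than a constant independent of $\omega$. By (b), the transverse cosets lie in finitely many $H$–orbits.

Suppose that $\omega$ is not transverse. Then $\phi_{\sigma_i}=\mu_i\phi_{\tau_i}$ on $J_i$ for some rational number $\mu_i$. Evaluate on the element of $J_i\cap J_{i+1}$ supplied by Lemma 8, and use Lemma 7. This shows that each $\mu_i$ is non-zero and is determined by $\sigma_i$, and that
$$\mu_{i+1}=\mu_i\rho_i/\lambda_i.$$
In particular the $\mu_i$ take only finitely many values as $\omega$ varies. Put $v_i=h(\omega,z_i)/\mu_i$. By Lemma 7, $|v_{i+1}-\lambda_iv_i|$ is bounded independently of $\omega$. Hence
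$$|v_l|\le\lambda|v_0|+c'$$
for a constant $c'$.

Write $v(\omega)=v_0$. If $\omega\gamma$ is also not transverse, then $v(\omega\gamma)=v_l$, because $\gamma$ carries the tiles of $H$ and $\omega\gamma$ at $z_0$ to $\tau_l$ and $\sigma_l$.

Now follow the sequence $\omega,\omega\gamma,\omega\gamma^2,\dots$. Either it contains a transverse coset, or eventually
$$|v(\omega\gamma^t)|\le 1+c'/(1-\lambda).$$
In the second case $|h(\omega\gamma^t,z_0)|$ is bounded by a constant independent of $\omega$. By (b) this leaves finitely many possibilities for $\omega\gamma^t$. So $H$ has finitely many orbits on $H\backslash\Gamma$. ∎

**Corollary** *Every admissible lattice in $\mathrm{Isom}(\mathbb H^n)$, $n\geq4$, has a finitely generated maximal subgroup of infinite index. In particular, an arithmetic lattice of simplest type in $\mathrm{Isom}(\mathbb H^n)$ has such a subgroup if and only if $n\geq4$.*

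**Proof** Write $\Gamma=HFH$ with $F$ finite. A subgroup containing $H$ is a union of double cosets, and so is generated by $H$ and a subset of $F$. Thus there are finitely many such subgroups, and all are finitely generated. Choose one which is maximal among those different from $\Gamma$. It is a maximal subgroup of $\Gamma$, and it has infinite index by Theorem 1. The cases $n=2,3$ are excluded by [Sc] and [GSS]. ∎

**Remark** The essential use of $n\ge4$ is in Lemma 5, where the hypersurface groups have to fibre; surface groups do not. The argument does not apply to lattices without a totally geodesic hypersurface of finite volume, such as the odd-dimensional arithmetic lattices which are not of simplest type. We also do not know whether the maximal subgroups can be chosen finitely presented.
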